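\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rob}{\mathcal{R}}
\newcommand{\sH}{\mathsf{H}}
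\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\tri}{\mathrm{tri}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}

\title{Companion Points and Classicality for $GL_n$ over CM Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the points of the eigenvariety of $GL_n$ over a CM field that share a Galois representation, with no self-duality assumption. Hansen conjectured a description of these points, and Qian proved its local analogue. We prove the global description, allowing the tame level to vary, at generic points of regular integral weight, and for a fixed triangulation in any regular weight. We also prove that the Galois representation at a regular generic point is automorphic if it is de Rham. We assume that the residual representation is absolutely irreducible and decomposed generic, and we impose a condition on the splitting of $p$. No patching is used.
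\end{abstract}

\maketitle

\section{Introduction}

A finite slope $p$-adic eigenform carries two pieces of data. One is a Galois representation $\rho$, which records the Hecke eigenvalues away from $p$. The other is a character $\delta$, which records the weight and the Hecke eigenvalues at $p$. Given $\rho$, one wants to know which $\delta$ occur, and whether $\rho$ comes from a classical automorphic form. The first question is the characteristic zero counterpart of the weight part of Serre's conjecture, and the second is a case of the Fontaine--Mazur conjecture. Qian \cite{Qian} answered the local version of the first question. We treat both global questions for $GL_n$ over a CM field, where $\rho$ need not be self-dual and classical points are not expected to be dense.

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$, and let $L/\Q_p$ be a large finite extension. The points of the eigenvariety of $GL_n/F$ \cite{Han} are the finite slope systems of Hecke eigenvalues in overconvergent cohomology. A point gives a representation $\rho:G_F\to GL_n(L)$ and, through the Hecke operators at $p$, a character $\chi=(\chi_{v,i})$ of the torus $\prod_{v|p}(F_v^\times)^n$. Its \emph{parameter} is $\delta=(\delta_{v,i})$, where $\delta_{v,i}=\chi_{v,i}\epsilon^{1-i}$ and $\epsilon$ is the cyclotomic character. We write $\cE(\rho)$ for the set of parameters that occur with $\rho$ at some tame level. The corresponding points are called companions of one another. Put $\rho_v=\rho|_{G_{F_v}}$.

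\begin{definition}
Let $K/\Q_p$ be finite, and let $\cT$ be the rigid space of characters of $K^\times$.
\begin{enumerate}
\item Let $\fX$ be the rigid generic fiber of the framed deformation ring of a residual representation $\ov r$ of $G_K$. The trianguline variety $X_\tri(\ov r)\subset\fX\times\cT^n$ is the Zariski closure of the set $U_\tri^{\mathrm{reg}}$ of pairs $(r,\delta)$ such that $D_\rig(r)$ has a triangulation with parameter $\delta$, and $\delta$ lies in the open set $\cT^n_{\mathrm{reg}}$ of \cite[\S2.2]{BHS1}.
\item Let $\delta\in\cT^n$ have weight $h=(h_{\tau,i})$, where $\tau$ runs over the embeddings of $K$ in $L$. We call $\delta$ \emph{regular} if $h_{\tau,i}\neq h_{\tau,j}$ for all $\tau$ and $i\ne j$, and \emph{generic} if $\delta_i\delta_j^{-1}$ is not algebraic for $i\neq j$.
\item We write $h'\preceq h$ if $h'$ is obtained from $h$ by a sequence of moves, each exchanging two entries $h_{\tau,i}$, $h_{\tau,j}$ with $i<j$ and $h_{\tau,i}-h_{\tau,j}\in\Z_{>0}$. We write $\delta'\preceq\delta$ if $\delta'\delta^{-1}$ is algebraic and the weights satisfy $h'\preceq h$.
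\end{enumerate}
A global parameter is regular, or generic, if it is so at every $v|p$.
\end{definition}

The following is \cite[Conjecture 1.2.5]{Han}, without its assertions on the tame level and on the nonemptiness of $\cE(\rho)$. Breuil \cite{Bre} made the corresponding conjecture for unitary groups.

\begin{conj}\label{conj}
Let $\rho$ be absolutely irreducible with $\cE(\rho)\neq\emptyset$. For any character $\delta'$, the following conditions are equivalent:
\begin{enumerate}
\item $\delta'\in\cE(\rho)$.
\item For every $v|p$, $D_\rig(\rho_v)$ has a triangulation with parameter $\preceq\delta'_v$.
\end{enumerate}
\end{conj}

For the eigencurve, the two questions were studied by Kisin \cite{Kis}, Breuil--Emerton \cite{BE} and Bergdall \cite{Berg}. For definite unitary groups, \cite{BHS2} answers both at generic crystalline points under the Taylor--Wiles hypotheses; see also \cite{Ding,Wu}. The fibers of $X_\tri(\ov r)\to\fX$ are described in \cite{BHS2} in the crystalline case, and in \cite{Qian} for general regular weights under a genericity condition. These global arguments concern eigenvarieties of the same dimension as weight space. For $GL_n$ over a CM field, McDonald \cite{McD}, building on \cite{Fu}, proved that the $\rho_v$ are trianguline with the expected Sen weights. That result restricts the possible parameters, but it produces neither companion points nor classical forms.

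We work under two hypotheses.
\begin{itemize}
\item[(H1)] The prime $p$ is odd and splits in an imaginary quadratic subfield $F_0$ of $F$, and $F^+$ has at least two places above $p$.
\item[(H2)] The representation $\ov\rho$ is absolutely irreducible and decomposed generic. The latter means that some prime $\ell\ne p$ splits completely in $F$, and at each place above $\ell$ the representation $\ov\rho$ is unramified and no two of its Frobenius eigenvalues have ratio $\ell$.
\end{itemize}
Our main results are the following (see Theorem \ref{main}).

\begin{theorem}\label{thmA}
Assume (H1) and (H2), and let $\delta\in\cE(\rho)$ be regular and generic. Then Conjecture \ref{conj} holds for every $\delta'$ such that $\delta'\delta^{-1}$ is algebraic. If the weights of $\delta$ are integers and no $\epsilon\delta_{v,i}\delta_{v,j}^{-1}$ is algebraic, then it holds for every $\delta'$, and
\[
\cE(\rho)=\prod_{v|p}\{\delta'_v:(\rho_v,\delta'_v)\in X_\tri(\ov\rho_v)\}.
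\]
\end{theorem}

\begin{theorem}\label{thmB}
Assume (H1) and (H2), and suppose that $\cE(\rho)$ contains a regular generic parameter. If $\rho$ is de Rham at every $v|p$, then $\rho$ is attached to a regular algebraic cuspidal automorphic representation of $GL_n(\mathbb A_F)$.
\end{theorem}

There is no condition on the slope, and $\ov\rho$ is not assumed to have a classical lift. Steinberg parameters are allowed in Theorem \ref{thmB} and in the first part of Theorem \ref{thmA}. For the converse of Theorem \ref{thmB} see \cite{AC,AHTW}. We do not control the tame level, and in non-integral weight we do not pass from one triangulation to another. Note also that (H1) excludes imaginary quadratic fields.

We now outline the argument. Overconvergent cohomology extends to a functor on a deformed category $\cO$, and the companion points correspond to the Verma modules. For $GL_2$ there are maps from the Verma module to its dual and back, whose composite is the weight variable $\kappa$. Their cokernels account for the companion form and for the classical form. On the trianguline variety one has a factorization $\kappa=\Delta\xi$, where $\Delta$ vanishes at critical points and $\xi$ at de Rham points. We show that the two factorizations agree, in every rank (Propositions \ref{shap} and \ref{parab}). For a functor with values flat over weight space, this can be checked in codimension one.

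The cohomology of $GL_n/F$ is torsion over weight space, so we recover it from a functor that is flat. It occurs in the boundary of the Shimura variety of $\mathrm U(n+m,n+m)$. When $m$ is large, passing to infinite level in all directions but one factor $GL_n(F_v)$ concentrates the compactly supported cohomology in the middle degree. This gives an exact functor $\Phi$, and the cohomology of $GL_n/F$ is a higher Tor group of $\Phi$ (Proposition \ref{compare}). Finite slope classical points are not known to be dense at infinite level. We replace their density by an argument of Hartogs type (Proposition \ref{support}).

Several ideas are borrowed. The use of the boundary, of ordinary parts and of an auxiliary twist follows \cite{Sch,ACC,CN}, where the group is $\mathrm U(n,n)$. Functors from category $\cO$ to sheaves on $X_\tri$ appear in \cite{BHS2,EGH,HHS}, and the description of patched Verma and dual Verma modules in \cite{EGH,HHS} suggested Proposition \ref{shap}. Reduction to subgeneric weights is a standard method of Jantzen and Soergel, and the induction in Proposition \ref{walls} imitates the construction of Shapovalov elements.

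\subsection*{Notations and Conventions}
We enlarge $L$ when necessary. Uniformizers correspond to geometric Frobenius elements, and $\epsilon$ has weight $1$. We use the notation of \cite{KPX} for $(\varphi,\Gamma)$-modules over the Robba ring $\rob$, and write $x^{h_i}=\prod_\tau\tau(x)^{h_{\tau,i}}$.

Tame levels are principal congruence subgroups of a sufficiently divisible integer level. Hecke algebras are generated by the usual operators at the good places over primes that split in $F_0$. Galois representations, normalized as in \cite[\S2.3]{ACC}, are attached to the mod $p$ eigensystems of general linear and quasi-split unitary groups \cite{Sch,ACC}, and to the points of the eigenvariety \cite{JN}. If $\pi$ is a cohomological cuspidal representation of a quasi-split unitary group, then $\rho_\pi$ is de Rham at $v|p$ with the weights prescribed by $\pi_\infty$, and its Weil--Deligne representation corresponds to $\pi_v$ \cite[Theorem 2.3.3]{ACC}. The action of the center shows that every $\delta\in\cE(\rho)$ satisfies
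\begin{equation}\label{det}
\delta_{v,1}\cdots\delta_{v,n}=\det\rho_v .
\end{equation}

Let $H$ be a compact $p$-adic Lie group and $\mathfrak h=\mathrm{Lie}(H)\otimes_{\Q_p}L$. We write $\Lambda(H)=\cO_L[[H]]$, and $D(H)$ for the algebra of locally analytic distributions. For the subgroups of Iwahori groups used below, $H(\nu)$ is the congruence subgroup of level $p^\nu$, $\nu\ge2$. Fix $r_0\in|L^\times|$ with $p^{-1}<r_0<p^{-1/(p-1)}$, and let $D_\nu(H)$ be the completion of $D(H)$ for the norm of radius $r_0^{1/p^{\nu-2}}$ attached to $H(2)$. Then $D(H)=\varprojlim D_\nu(H)$, and we use two facts \cite[\S4]{ST}, \cite{Schm}.
\begin{itemize}
\item[(D1)] $D_\nu(H)$ is a noetherian Banach algebra. Both $D_\nu(H)$ and $D(H)$ are flat over $\Lambda(H)$.
\item[(D2)] $D_\nu(H)=\bigoplus_{g\in H/H(\nu)}g\,\cU_\nu(\mathfrak h)$, where $\cU_\nu(\mathfrak h)$ is the $p$-adic completion of the enveloping algebra of a Lie lattice, with $p$ inverted. Hence $D_\nu(H)$ and $D(H)$ are flat over the enveloping algebra $\cU(\mathfrak h)$.
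\end{itemize}
A subscript $\nu$ on a construction means that $D$ is replaced by $D_\nu$.

\section{Definition of an exact functor}\label{s2}

From now on we assume (H1) and (H2), and fix $\delta\in\cE(\rho)$ with Hecke character $\chi$. We work at one place $v|p$ at a time. Put $K=F_v$, $r=\rho_v$, $G=GL_n(K)$, $f=[F^+:\Q]$ and $f_v=[K:\Q_p]$, so that $f_v<f$. Fix a uniformizer $\varpi$ of $K$. Let $B=TN$ be the upper triangular Borel subgroup, $\ov N$ the lower unipotent subgroup, and $I$ the Iwahori subgroup attached to $B$. A superscript $\circ$ denotes intersection with the relevant Iwahori subgroup. Let $T^+$ be the monoid of $s\in T$ with $sN^\circ s^{-1}\subset N^\circ$.

\begin{definition}
Let $\sO$ be the category of finitely generated $\cU(\fg)$-modules $M=\bigoplus M_\gamma$, graded by the root lattice compatibly with the grading of $\fg$, on which $\ov{\mathfrak n}$ acts locally nilpotently. The group $\ov N$ acts on $M$ by exponentiation, and $T$ acts on $M_\gamma$ by $\gamma$. The ring $S=\cU(\mathfrak t)$ acts by endomorphisms of every object, with $y\in\mathfrak t$ acting on $M_\gamma$ as $y-\gamma(y)$.
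\end{definition}

We give $\mu\in\mathfrak t^*$ the coordinates $h_{\tau,i}=-\mu_{\tau,i}-i+1$. Let $\MM=\cU(\fg)/\cU(\fg)\ov{\mathfrak n}$. Its fiber at $h$ is the Verma module $\sM(h)$, with simple quotient $\sL(h)$. We call $h$ \emph{dominant} if each $(h_{\tau,i})_i$ is a strictly decreasing sequence of integers; then $\sL(h)$ is an algebraic representation. By the theorems of Verma and Bernstein--Gelfand--Gelfand, $\sL(h')$ is a constituent of $\sM(h)$ if and only if $h'\preceq h$, and in that case $\sM(h')\subset\sM(h)$ \cite[Chapters 4, 5]{Hum}. We write $M\langle\gamma\rangle$ for $M$ with its degrees raised by $\gamma$.

Every object of $\sO$ is a quotient of some $\cU(\fg)\otimes_{\cU(\ov{\mathfrak n})}E$ with $\dim E<\infty$. This module is $S$-torsion free, and is a sum of Verma modules over the fraction field of $S$. So every object is a subquotient of a finite sum of modules $\MM\langle\gamma\rangle$.

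For a right $D(I)$-module $Z$, let $Z\odot M$ be the space of $\ov N^\circ$-coinvariants of $Z\otimes_{\cU(\fg)}M$. Put $\cD(M)=D(I)\odot M$, so that $Z\odot M=Z\otimes_{D(I)}\cD(M)$.

\begin{lemma}\label{exact}
We have $\cD(M)\cong D(B^\circ)\otimes_{\cU(\mathfrak b)}M$, and likewise for $\cD_\nu$. The functors $\cD$ and $\cD_\nu$ are exact.
\end{lemma}

\begin{proof}
Both sides are right exact. For $M=\cU(\fg)\otimes_{\cU(\ov{\mathfrak n})}E$ both equal $D(B^\circ)\otimes_LE$, since $I=B^\circ\ov N^\circ$. Exactness follows from (D2).
\end{proof}

An element $s\in T^+$ acts on $\cD(M)$ by conjugation on $D(B^\circ)$ and by its action on $M$. This gives Hecke operators $U_s$ on cohomology with coefficients in $\cD(M)$ or $\cD_\nu(M)$. If $Z$ is a $D(G)$-module, the corresponding operator on $Z\odot M$ is
\begin{equation}\label{hecke}
U_s(z\otimes x)=\sum_{g\in s^{-1}\ov N^\circ s\backslash\ov N^\circ}z(sg)^{-1}\otimes sgx .
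\end{equation}
For $s\in T^\circ$ the operators come from an action of $D(T^\circ)$ on $\cD(M)$, whose derivative is the negative of the action of $\mathfrak t\subset S$. Shifting the grading by $\gamma$ multiplies $U_s$ by $\gamma(s)$. On $\cD_\nu(\MM)$ every $s\in T^+$ has norm at most $1$.

The same definitions apply to the product of the groups $GL_n(F_{v'})$, $v'|p$. Let $X$ be the locally symmetric space of $GL_n/F$ with Iwahori level at $p$; it has dimension $n^2f-1$. If $M_p$ has finite length, let $\cD(M_p)_\chi$ be the direct summand of $\cD(M_p)$ on which the compact torus has generalized eigencharacter $\chi$.

\begin{definition}
Fix a finite length module $M^v$ at the places $v'\neq v$. For $M\in\sO$ of finite length, $\sH^q(M)$ is the generalized $(\rho,\chi)$-eigenspace in $H^q(X,\cD(M\boxtimes M^v)_\chi)$.
\end{definition}

By Riesz theory these spaces are finite dimensional, form a cohomological $\delta$-functor, and can be computed with $\cD_\nu$ for large $\nu$. Verma modules give the distribution modules of \cite{Han}. Thus if $\gamma$ is in the root lattice and $\delta\gamma^{-1}$ has weight $h$, then $(\rho,\delta\gamma^{-1})$ is a point of the eigenvariety of our tame level exactly when $\boxtimes_{v'|p}\,\sM(h_{v'})\langle\gamma_{v'}\rangle$ has nonzero $\sH^*$.

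We now introduce the unitary group. Put $m=n^2f+n$ and $\wt n=2n+2m$.

\begin{lemma}\label{aux}
After twisting $\rho$ by a finite order character unramified at $p$, there is a cuspidal representation $\sigma$ of $\mathrm U(m,m)$, unramified at $p$ and cohomological for trivial coefficients, such that
\[
\wt\rho=\rho\oplus\rho_\sigma\epsilon^{-n}\oplus\rho^{c,\vee}\epsilon^{1-\wt n}
\]
has the following properties.
\begin{enumerate}
\item $\ov\rho_\sigma$ is absolutely irreducible, and the reduction of $\wt\rho$ is decomposed generic.
\item On $G_K$, $\ov r$ has no constituent in common with the reductions of the other two summands. Among the $n$-dimensional sums of constituents of the reduction of $\wt\rho|_{G_K}$, only $\ov r^{\mathrm{ss}}$ has determinant $\det\ov r(\varpi)$ at $\varpi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\ell$ as in (H2). Choose a totally real cyclic extension $E^+/F^+$ of degree $2m$, unramified at $p$ and split at $\ell$. Choose a conjugate self-dual Hecke character $\theta$ of $E^+F$, unramified at $p\ell$, whose components above each infinite place of $F$ are $(z/\ov z)^j$ for $j=\pm\frac12,\dots,\pm\frac{2m-1}2$. A finite order character $\eta$ can be prescribed at finitely many places \cite[Lemma 4.1.1]{CHT}. Multiplying $\theta$ by a suitable $\eta/\eta^c$, we make the mod $p$ Frobenius eigenvalues of the induced Galois representation distinct and generic above $\ell$. It is then residually absolutely irreducible. The automorphic induction of $\theta$ is cuspidal and descends to the required $\sigma$ \cite[Theorem 2.5.2]{Mok}.

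Now twist $\rho$ by a character unramified at $p\ell$ and trivial at $v^c$, whose Frobenius values at $v$ and above $\ell$ are sufficiently general roots of unity. This gives (1). Let $\alpha$ be the value at $v$. If $j$ dimensions of a sum of constituents come from $\ov r$, its determinant at $\varpi$ is multiplied by $\alpha^j$. So (2) excludes only finitely many residue classes of $\alpha$.
\end{proof}

Twisting does not change $\sH^q$ once the tame level is divisible enough. We fix a level that works for every $v$, and at which each $\sigma$ has invariants.

Let $\wt G=\mathrm U(n+m,n+m)$, defined by an antidiagonal form. Choosing one place in each conjugate pair above $p$, including $v$, we identify $\wt G_p=\wt G(F^+\otimes\Q_p)$ with a product of groups $GL_{\wt n}$. Let $J$ be its standard Iwahori subgroup, and $\wt X$ the locally symmetric space of level $J$, of complex dimension $d=(n+m)^2f$. We use two lower block triangular parabolic subgroups.
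\begin{itemize}
\item $P\subset\wt G$ has blocks $(n,2m,n)$ and Levi factor $\mathrm{Res}_{F/F^+}GL_n\times\mathrm U(m,m)$, with $GL_n$ in the first block. Let $X_\sigma$ and $J_\sigma$ be the locally symmetric space and the Iwahori subgroup of $\mathrm U(m,m)$.
\item $Q\subset\wt G_p$ has blocks $(n,\wt n-n)$ at $v$, and is the whole group in the other factors. Its Levi factor is $G\times G'$. Put $J'=J\cap G'$.
\end{itemize}
Their unipotent radicals in $\wt G_p$ are $\ov N_P$ and $\ov N_Q$, with opposites $N_P$ and $N_Q$. We have $\dim\ov N_P=(n^2+4mn)f$.

For a $\Lambda(J)$-module $E$, the cohomology of $\wt X$, of its Borel--Serre boundary $\partial\wt X$, and with compact support, is obtained by tensoring a perfect complex of $\Lambda(J)$-modules with $E$. \emph{We always take the direct summand cut out by the maximal ideal of the completed Hecke algebra that corresponds to the reduction of $\wt\rho$, and omit it from the notation.}

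\begin{proposition}\label{vanish}
Let $E$ be a $\Lambda(J)$-module.
\begin{enumerate}
\item $H^i(\wt X,E)=0$ for $i<d$, and $H^i_c(\wt X,E)=0$ for $i>d$. Moreover $H^d(\wt X,E)$ is the kernel of a fixed matrix over $\Lambda(J)$ acting on a finite sum of copies of $E$.
\item $H^i(\partial\wt X,E)$ is a sum of a fixed number of copies of $\bigoplus_wH^i(X_w,E)$. Here $w$ runs over Weyl representatives of $P\backslash\wt G_p/J$, and $X_w$ is a bundle of nilmanifolds over $X\times X_\sigma$.
\item Suppose $E\cong D(H)\hot E'$ or $D_\nu(H)\hot E'$ as a module for a subgroup $H\subset J$, with $E'$ a Fr\'echet space. Then $H^i(X_w,E)=0$ for $i<m^2f+\dim(w^{-1}\ov N_Pw\cap H)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The vanishing in (1) holds for mod $p$ coefficients, at any level and any decomposed generic maximal ideal, by \cite[Theorem 1.1]{CS} as extended in \cite[Theorem 1.3]{Kos}. So the minimal complexes of projective modules lie in degrees $\ge d$ and $\le d$ respectively, which gives (1).

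Consider the boundary stratum with Levi factor $\prod GL_{n_i}\times\mathrm U(m',m')$. The Galois representation of a mod $p$ eigensystem in its cohomology has two summands of dimension $n_i$ for each $i$, and one of dimension $2m'$ (compare the proof of \cite[Theorem 2.4.2]{ACC}). The reduction of $\wt\rho$ has irreducible summands of dimensions $n,2m,n$, with $2m>n$. So only the stratum of $P$ contributes. The Iwasawa decomposition away from $p$ and the Bruhat decomposition at $p$ now give (2).

For the same reason, the boundary of $X_\sigma$ has no cohomology at $\ov\rho_\sigma$. By the vanishing theorem for $\mathrm U(m,m)$, the cohomology of $X_\sigma$ at $\ov\rho_\sigma$, with any coefficients, lies in degree $m^2f$. The cohomology of the fibers of $X_w$ is that of the group $(w^{-1}\ov N_Pw)^\circ$. Let $Y$ be the intersection of this group with $H$. By (D1), $D(H)$ and $D_\nu(H)$ are flat over $\Lambda(Y)$, so their $Y$-cohomology lies in degree $\dim Y$. The complexes computing it are strict, so $H^j(Y,E)=0$ for $j<\dim Y$. A subgroup of a nilpotent group is subnormal, so the same vanishing holds for $(w^{-1}\ov N_Pw)^\circ$. The Leray spectral sequence gives (3).
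\end{proof}

For a finitely presented $D(I)$-module $E$, put
\[
\ind E=D(J)\otimes_{D(I\ov N_Q^\circ)}E\cong D(N_Q^\circ J')\hot E .
\]

\begin{cor}\label{conc}
For the coefficient modules $\ind E$ and $D(J)$, and their Banach versions, $H_c^i$ vanishes for $i\neq d$, and $H^d_c=H^d$.
\end{cor}

\begin{proof}
The roots of $w^{-1}\ov N_Pw$ outside $N_QG'$ lie in the first $n$ columns at $v$, and there are at most $n+2m$ in each column. By Proposition \ref{vanish}, the boundary cohomology vanishes in degrees less than
\[
m^2f+(n^2+4mn)f-n(n+2m)f_v=d+2mn(f-f_v)-n^2f_v .
\]
This exceeds $d$, because $f_v<f$. So $H^i_c=H^i$ for $i\le d$.
\end{proof}

The space $\cN=H^d_c(\wt X,D(J))$ is dual to the locally analytic vectors in completed cohomology, so it is a $D(\wt G_p)$-module. By Corollary \ref{conc}, $H^{d-j}_c(\wt X,E)=\Tor_j^{D(J)}(\cN,E)$ for every $D(J)$-module $E$, and
\[
\Psi(M)=\cN_{\ov N_Q^\circ}\odot M=H^d(\wt X,\ind\cD(M))
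\]
is an exact functor from $\sO$ to Fr\'echet spaces. It is the limit of exact functors $\Psi_\nu$ to Banach spaces. For $1\le i\le n$, let $U_i$ be the operator attached to $s_i=\mathrm{diag}(\varpi1_i,1_{\wt n-i})$. Put $U=(U_1\cdots U_n)^{e_K}$, where $e_K$ is the ramification index of $K$. By \eqref{det}, $\zeta=\chi(s_n)$ is a unit.

The operators $(U_n-\zeta)^{k!}$ converge pointwise on $H^d_c(\wt X,\Lambda(J/\ov N_Q^\circ))$, which is a limit of finite $U_n$-modules. The image of this module spans a dense subspace of $H^d_c(\wt X,D_\nu(J/\ov N^\circ_Q))$, on which $U_n$ is power bounded. Each $\Psi_\nu(M)$ is a quotient of a finite sum of copies of the latter space. So the operators converge pointwise on $\Psi_\nu(M)$ and on $\Psi(M)$, to a continuous idempotent $1-\mathsf e$.

\begin{definition}
Put $\Phi(M)=\mathsf e\Psi(M)$ and $\Phi_\nu(M)=\mathsf e\Psi_\nu(M)$.
\end{definition}

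These functors are exact. The operator $U_n$ is invertible on $\Phi(M)$, and $U_n-\zeta$ is invertible on the complement. For $g\in G'$ and large $k$, formula \eqref{hecke} for $\ov N_Q^\circ$ defines $U_{s_n^kg}$. The operators $U_n^{-k}U_{s_n^kg}$ make $\Phi(M)$ a $D(G')$-module, with a commuting action of $T^+$.

We now recover $\sH^q$ from $\Phi$. Let $I^v$ be the Iwahori subgroup of $\prod_{v'\ne v}GL_n(F_{v'})$, viewed in $G'$, and put
\[
W=D(J')\otimes_{D(I^v(\ov N_P\cap J'))}\cD(M^v)_\chi .
\]
Let $Z$ be a $D(G')$-module with commuting actions of $T^+$ and of the Hecke algebra. Formula \eqref{hecke} for $G'$ defines Hecke operators at the places $v'\ne v$ on $Z\otimes_{D(J')}W$, hence on its derived functors. The group $J_\sigma$ acts on $W$ on the right. Put $y=U-\chi(U)$, where $\chi(U)$ is the eigenvalue prescribed by $\chi$. For $0\le q<n^2f$, define
\[
\cH^q(Z)=\Big(\Tor^{D(J')}_{d-1-m^2f-q}\big([Z\to Z[1/y]],W\big)\{\chi\}\Big)_{J_\sigma}\{\wt\rho\}.
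\]
Here $Z$ sits in degree $0$, braces denote generalized eigenspaces, and the subscript denotes coinvariants. For $\{\chi\}$ we use a large finite set of operators $U_s$, whose elements $s$ topologically generate the torus.

\begin{proposition}\label{compare}
There is an integer $c\geq1$ such that $\cH^q(\Phi(M))\cong\sH^q(M)^{\oplus c}$, functorially in $M$ of finite length.
\end{proposition}

\begin{proof}
We may replace $\cD(M)$ by its summand $\cD(M)_\chi$. Put
\[
E=\cD(M\boxtimes M^v)_\chi\hot D(J_\sigma),\qquad \wt W=D(J)\otimes_{D(P^\circ)}E\cong D(N_P^\circ J_\sigma)\hot\cD(M\boxtimes M^v)_\chi .
\]

\emph{Step 1.} By Lemma \ref{exact} and (D1), $W$ has a resolution by finite free $D(J')$-modules. As a right module, $\ind\cD(M)_\chi$ is the completed tensor product of a Fr\'echet space with $D(J')$. Tensoring with it therefore gives a resolution of $\wt W$, and Corollary \ref{conc} yields
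\[
\Tor_j^{D(J')}(\Psi(M),W)=H_c^{d-j}(\wt X,\wt W).
\]
In terms of $\cN$, this computes the derived coinvariants of a unipotent group in two stages. Formula \eqref{hecke} is transitive, so the isomorphism respects Hecke operators once $U_n$ is inverted. By Proposition \ref{vanish}(1), $H^{i+1}_c(\wt X,\wt W)=H^i(\partial\wt X,\wt W)$ for $i\le m^2f+n^2f$. We only use these degrees.

\emph{Step 2.} Let $w\ne1$. In some factor $GL_{\wt n}$, the blocks $A'_1,A'_2,A'_3$ of $w^{-1}Pw$ differ from the blocks $A_1,A_2,A_3$ of $P$. Suppose $j\in A'_1\setminus A_1$. Then the entries $(i,j)$ with $i\in A_2\cap A'_2$ lie in $w^{-1}\ov N_Pw$, and also in $N_P$ or in the middle block of $P$. The case $A_3'\neq A_3$ is symmetric. So $w^{-1}\ov N_Pw\cap N_P^\circ J_\sigma$ has dimension at least $2m-2n>n^2f$, and by Proposition \ref{vanish}(3) only $X_1$ contributes in our degrees. Extension by zero from $X_1$ intertwines the Hecke operators of $P$ and of $\wt G$, because $PJs^{-1}J=PJ$ when $s$ contracts $N_P^\circ$.

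\emph{Step 3.} Let $z$ be the scalar $p\in GL_n(F\otimes\Q_p)$, and put $y_1=U_z-\chi(z)$. The number $\chi(z)$ is a unit. Since $z$ strictly contracts $N_P$, its powers tend to $0$ in norm on each Banach completion of $\wt W/E$. On $X_1$ the operator $U_z$ is given by a single coset. So $y_1$ is invertible on cochains with values in the unit balls of these completions, and hence on $H^*(X_1,\wt W/E)$.

In the Leray spectral sequence of $X_1\to X\times X_\sigma$ with coefficients $E$, the operator $U_z$ has finite order on the row of fiber degree $0$. On the other rows it is a direct sum of operators of finite order multiplied by positive powers of $p$. Hence $y_1$ is invertible on the kernel and cokernel of
\[
H^i(X\times X_\sigma,E)\to H^i(X_1,\wt W).
\]

\emph{Step 4.} The cohomology of $X_\sigma$ with coefficients $D(J_\sigma)$ is a finite projective $D(J_\sigma)$-module $\cN_\sigma$ in degree $m^2f$. Let $y_2=U_s-\chi(s)$, with $s$ strictly contracting at all places. Riesz theory splits the complex of $X$ into a finite dimensional part on which $y_2$ is nilpotent, and a part on which $y_2$ is invertible.

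Combining the steps, in our degrees $\Tor_j(\Phi(M),W)$ is the direct sum of a part on which $y_1$ is invertible, a part on which $y_2$ is invertible, and the tensor product of a finite dimensional space with $\cN_\sigma$. The first two parts contribute nothing to $\cH^q$. On the third, $y$ satisfies a polynomial equation, so the map that inverts $y$ is surjective and kills the generalized $\chi$-eigenspace. Therefore $\cH^q(\Phi(M))$ is a sum of copies of the generalized $\wt\rho$-eigenspace in
\[
H^q(X,\cD(M\boxtimes M^v)_\chi)\{\chi\}\otimes H^{m^2f}(X_\sigma,L).
\]
An eigensystem contributing to it is $\rho_\sigma$ on the second factor, and $\rho$ or $\rho^{c,\vee}\epsilon^{1-\wt n}$ on the first. The last case is excluded by \eqref{det} and Lemma \ref{aux}(2). The eigensystem $\rho_\sigma$ does occur, so $c\ge1$.
\end{proof}

\section{The properties of the Functor}\label{s3}

\subsection{Classical Points}

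Fix an embedding $\tau$ and a subset $C\subset\{1,\dots,n\}$. A \emph{wall of type $C$} is an affine subspace $\fw\subset\mathfrak t^*$ defined by giving the differences $h_{\tau,i}-h_{\tau,j}$, for $i<j$ in $C$, positive integer values. Let $\LL_\fw$ be the image of $\MM$ in the simple module whose weight is the generic point of $\fw$. For $C=\emptyset$ it is $\MM$. For an interval $C$ it is the family of parabolic Verma modules over $\fw$, since that family is torsion free and generically simple.

\begin{lemma}\label{dense}
\begin{enumerate}
\item Let $\Xi$ be a set of integral points of $\fw$ that is dense in $\fw(\Z_p)$. Then $\Phi_\nu(\LL_\fw)\to\prod_{h\in\Xi}\Phi_\nu(\sL(h))$ is injective.
\item For dominant $h$, $\Phi_\nu(\sL(h))$ embeds continuously and Hecke equivariantly in a product of spaces of cuspidal cohomology for $\wt G$. These have level $J(\nu)\ov N^\circ\ov N_Q^\circ$ at $p$, and algebraic weights that extend $h$.
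\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{vanish}(1), it suffices to prove injectivity on coefficient modules.

(1) Grade $M=\LL_\fw$ by height, with pieces $M_k$, and put $S_\nu=\cU_\nu(\mathfrak t)$. Choose a graded presentation of $M$ over $\cU(\mathfrak b)$. After base change to $\cU_\nu(\mathfrak b)$, the free modules are completed direct sums of their graded pieces, and the submodule of relations is closed. So $\cU_\nu(\mathfrak b)\otimes M$ embeds in $\prod_kS_\nu\otimes_SM_k$. The Shapovalov form embeds $M_k$ in a finite free module over $\fw$, and the map to its fiber at $h$ factors through $\sL(h)$. Now $S_\nu$ is flat over $S$, and $\Xi$ is Zariski dense in the polydisc $\fw\cap\mathrm{Sp}\,S_\nu$. We conclude by (D2) and Lemma \ref{exact}.

(2) Let $V'$ be an irreducible algebraic representation of $G'$ that, together with $h$, gives a dominant weight of $\wt G_p$. Let $V$ be the corresponding representation, so that $V^{\ov N_Q}=\sL(h)\otimes V'$. Each vector of $V'$ gives a map
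\[
\ind\cD_\nu(\sL(h))\to V\otimes L[J/J(\nu)\ov N^\circ\ov N_Q^\circ],
\]
compatible with normalized Hecke operators. By (D2), the source is a direct sum over these cosets of translates of $\cU_\nu(\mathfrak n_Q)\hot\cU_\nu(\fg')\otimes\sL(h)$. Consider an element of the latter space killed by all the maps with $V'$ of regular weight. Its component in $\mathrm{Sym}^k\mathfrak n_Q\otimes\cU_\nu(\fg')\otimes\sL(h)$ is also killed, as one sees from the action of $s_n$ on $V$. The map $\mathrm{Sym}^k\mathfrak n_Q\otimes\sL(h)\otimes V'\to V$ is injective when the weight of $V'$ is sufficiently dominant. So the coefficients in $\cU_\nu(\fg')$ kill all such $V'$.

The matrix coefficients of an element of $\cU_\nu(\fg')$ on Verma modules are continuous in the weight. So these elements kill all Verma modules of integral weight, and hence all algebraic representations. They are then zero, because polynomials are dense in the analytic functions on a congruence subgroup.

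Finally, the resulting classes come from $H^d_c$, so they are represented by square integrable automorphic forms. The weight is regular at the infinite places that correspond to a second $p$-adic place of $F^+$. The forms are tempered there, and hence cuspidal by the argument of \cite{Wal}.
\end{proof}

\begin{lemma}\label{ord}
Let $\pi$ contribute to the image of $\Phi_\nu(\sL(h))$ in Lemma \ref{dense}(2). Then $\rho_\pi|_{G_K}$ has a de Rham subrepresentation $r_\pi$ of dimension $n$ and weights $h$, with $\ov r_\pi^{\mathrm{ss}}=\ov r^{\mathrm{ss}}$. If a finite slope eigenvector belonging to $\pi$ in this image has parameter $(x^{h_i}\phi_i)_i$, then $\mathrm{WD}(r_\pi)^{\mathrm{ss}}=\bigoplus\phi_i$. If the $\phi_i$ are distinct, then $T^+$ acts by scalars on its generalized eigenspace.
\end{lemma}

\begin{proof}
This is the usual argument for ordinary parts; compare \cite[\S3.1]{CN}. The operator $U_n$ has a unit eigenvalue, congruent to $\zeta$, on the $N_Q$-Jacquet module of $\pi_v$. So $\mathrm{WD}(\rho_\pi|_{G_K})^{\mathrm{ss}}$ has an $n$-dimensional summand whose Newton number is the height of the Hodge polygon at $n$. This point is a vertex of the Hodge polygon, since the weights are distinct. By weak admissibility it is a vertex of the Newton polygon. The summand is thus the part of smallest slopes, and it is a weakly admissible subobject. This defines $r_\pi$. We have $\det r_\pi(\varpi)\equiv\det r(\varpi)$, so Lemma \ref{aux}(2) identifies $\ov r_\pi^{\mathrm{ss}}$.

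For a finite slope eigenvector the summand is $\bigoplus\phi_i$. Its slopes separate it from the rest of the cuspidal support of $\pi_v$. If the $\phi_i$ are distinct, the geometric lemma shows that the $(\phi_i)_i$-part of the $NN_Q$-Jacquet module of $\pi_v$ is irreducible. This gives the last claim.
\end{proof}

Let $R$ be the framed deformation ring of $\ov r$, with generic fiber $\fX$.

\begin{proposition}\label{Raction}
The ring $\cO(\fX)$ acts continuously and functorially on $\Phi_\nu(M)$ and $\Phi(M)$, commuting with all the other operators. On the $\pi$-part in Lemma \ref{dense}(2) it acts through a point isomorphic to $r_\pi$. There is a point isomorphic to $r$ whose maximal ideal is nilpotent on $\cH^q(\Phi(M))$ for every $M$ of finite length.
\end{proposition}

\begin{proof}
Let $\T$ be the image of the completed Hecke algebra in the product over all $\pi$ as in Lemma \ref{ord}. It carries a determinant of $G_F$ that interpolates the $\rho_\pi$ and whose coefficients generate it topologically. So it is a complete noetherian local ring. By Lemma \ref{dense}, the Hecke action on $\Phi_\nu(\MM)$ factors through $\T$. The same holds for every $M$ by exactness.

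We now argue as in \cite[\S3.2]{CN}. Let $A$ be the image of $\T[[G_F]]$ in $\prod_\pi\mathrm{End}(\rho_\pi)$. It is a profinite Cayley--Hamilton algebra, and modulo its radical it is the product of three matrix algebras of sizes $n,2m,n$. By Lemma \ref{aux}(2), the idempotent $(1,0,0)$ lifts to an idempotent $e$ in the image of $\T[[G_K]]$. The structure theorem for residually multiplicity free Cayley--Hamilton algebras gives $eAe\cong M_n(\T)$ \cite[Theorem 2.22]{Che}. On $\rho_\pi$, the idempotent $e$ is the identity on $r_\pi$ and zero on the quotient, so it is a projector onto $r_\pi$. Hence $g\mapsto ege$ is multiplicative on $G_K$. It is a lift of $\ov r$ that specializes to each $r_\pi$, and it gives a map $R\to\T$.

Proposition \ref{compare}, applied to the Verma module of $\delta$, gives a point $\T\to L$ with determinant that of $\wt\rho$. As $\wt\rho$ is semisimple, it factors through $A$, and $e$ acts on its summand $\rho$ as the identity. So our lift specializes to $r$ at this point. This proves the last claim for $R$.

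Every element of the maximal ideal of the Hecke algebra has a power that carries the finitely generated module $H_c^d(\wt X,\Lambda(J))$ into its multiple by the maximal ideal of $\Lambda(J(2))$. It is therefore topologically nilpotent on $\Phi_\nu(M)$. So the action of $R$ on $\Phi_\nu(M)$ extends to $\cO(Y)$ for a large affinoid $Y\subset\fX$.
\end{proof}

Put $\fY=\fX\times\cT^n$. We use on $\cT^n$ the coordinates $\chi|_{T^\circ}$ and $\chi(s_i)$ of the corresponding Hecke character. Writing $\{\!\{u\}\!\}$ for entire power series, define
\[
\Phi^{\mathrm{fs}}(M)=\Phi(M)\{\!\{u\}\!\}/(1-uU).
\]
This is an $\cO(\fY)$-module, because entire functions of the continuous operators $U_i$ are defined. It is exact in $M$, because $1-uU$ is injective on power series. Let $\hO$ be the completed local ring of $\fY$ at $(r,\delta_v)$, with residue field extended to $\ov L$, and let $\fm$ be its maximal ideal. The ring $\hO$ is flat over $\cO(\fY)$.

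\begin{definition}
Put $\cF(M)=\Phi^{\mathrm{fs}}(M)\otimes_{\cO(\fY)}\hO$. This is an exact $S$-linear functor to $\hO$-modules with commuting actions of $D(G')$ and of the Hecke algebra.
\end{definition}

\begin{cor}\label{transfer}
Let $M$, $M_1$, $M_2$ have finite length.
\begin{enumerate}
\item If $\cF(M)=0$, then $\sH^*(M)=0$.
\item Let $\iota:M_1\to M_2$ be such that $\cF(\iota)$ is the product of an element of $\fm$ and an equivariant isomorphism. Then $\sH^q(M_1)$ and $\sH^q(M_2)$ have the same dimension. If it is nonzero, then $\sH^q(\iota)$ is not injective.
\end{enumerate}
\end{cor}

\begin{proof}
On $\Phi(M)\{\!\{u\}\!\}$, the Koszul complexes of the pairs $(y,1-uU)$ and $(y,1-u\chi(U))$ are isomorphic. The operator $1-u\chi(U)$ is injective with cokernel $\Phi(M)$. So $y$ is a quasi-isomorphism on the cone of $\Phi(M)\to\Phi^{\mathrm{fs}}(M)$, and both have the same $\cH^q$. The functor $\cH^q$ commutes with the flat base change to $\hO$. Propositions \ref{compare} and \ref{Raction} give
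\[
\cH^q(\cF(M))\cong\sH^q(M)^{\oplus c}\otimes_L\ov L,
\]
with $\fm$ acting nilpotently. Both claims follow, since $\cH^q$ is an $\hO$-linear functor.
\end{proof}

\subsection{Two Interpolation Results}

\begin{proposition}\label{support}
The ideal of $X_\tri(\ov r)$ in $\cO(\fY)$ kills $\Phi^{\mathrm{fs}}(\MM)$.
\end{proposition}

\begin{proof}
Let $\mathsf f$ be in this ideal, and lift it to an entire series in $u$. For $a\in\Z_{\ge0}$ put $\Phi_{\nu,a}(M)=\Phi_\nu(M)\langle p^au\rangle/(1-uU)$.

\emph{Step 1. If $h$ is dominant and all gaps $h_{\tau,i}-h_{\tau,i+1}$ are large in terms of $a$, then $\mathsf f$ kills $\Phi_{\nu,a}(\sM(h))$.}

The kernel of $\sM(h)\to\sL(h)$ is a quotient of a sum of modules $\MM\langle k\alpha\rangle$, with $\alpha$ a simple root of $N$ and $k$ a gap. On their $\Phi_\nu$ the operator $p^{-k}U$ is power bounded, so their $\Phi_{\nu,a}$ vanishes if $k>a$. We may therefore replace $\sM(h)$ by $\sL(h)$.

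Let $Y\subset\fX$ be an affinoid such that $\cO(Y)$ acts on $\Phi_\nu(\sL(h))$. A family over a reduced affinoid with a Zariski dense set of de Rham points of fixed weights is potentially semistable as a family \cite[Th\'eor\`emes B, C]{BeCo}. So a lift of Frobenius has an analytic characteristic polynomial, with invertible constant term, on the Zariski closure of the $r_\pi$ in $Y$. By Lemma \ref{ord}, the nonzero eigenvalues of $U$ are fixed multiples of monomials of fixed degree in its roots. Hence some polynomial $\mathsf P$ over $\cO(Y)$ with constant term $1$ vanishes on all of them. By Bernstein's uniform admissibility, the invariants of $\pi_v$ at level $p^\nu$ have dimension at most some $b$ independent of $\pi$. Lemma \ref{dense}(2) gives $(U\mathsf P(U))^b=0$. Thus
\[
\Phi_\nu(\sL(h))=\ker U^b\oplus\Phi',
\]
where $U$ has a continuous inverse on $\Phi'$. The first summand does not contribute to $\Phi_{\nu,a}$, and $\cO(\fY)$ acts on $\Phi'$.

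Let $Z\subset\fY$ be the set of points $(r',\delta')$ such that $r'$ has Sen weights $h$, $\delta'_i=x^{h_i}\phi_i$ with $\phi_i$ smooth, and one of the following holds:
\begin{itemize}
\item $\phi_i(\varpi)/\phi_j(\varpi)\in\{1,|\varpi|_K\}$ for some $i\ne j$;
\item $\Hom(\rob(\delta'_1\cdots\delta'_k),t_\tau\bigwedge^kD_\rig(r'))\neq0$ for some $k$ and $\tau$.
\end{itemize}
The set $Z$ is Zariski closed, since cohomology in families is given by a perfect complex \cite[Theorem 4.4.5]{KPX}. Consider a finite slope classical point outside $Z$. It is crystabelline, and the triangulation attached to the ordering $(\phi_i)_i$ has parameter $\delta'$, since otherwise the second condition would hold. So the point lies in $U_\tri^{\mathrm{reg}}$, and by Lemma \ref{ord} $\mathsf f$ kills its generalized eigenspace. If $\mathfrak c$ is the ideal of $Z$, it follows that $\mathsf f\mathfrak c^b$ kills $\Phi'$, and hence $\Phi_{\nu,a}(\sL(h))$.

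The last space is a module over an affinoid on which $|U_i|\le1$ and $|U|\ge p^{-a}$. There the valuations of the $\delta'_i(\varpi)$ are bounded in terms of $a$. We claim that this affinoid misses $Z$ when the gaps are large. The first condition is excluded by comparing valuations. Under the second, the saturation of the image is some $\rob(\eta)$, where the $\tau$-weight of $\eta$ is a Sen weight of $\bigwedge^kr'$ other than the largest. So $\eta$ is obtained from $\delta'_1\cdots\delta'_k$ by lowering the weights, one of them by at least a gap. Then $|\eta(\varpi)|>1$, which is impossible inside an \'etale module. So $\mathfrak c$ generates the unit ideal of the affinoid, and Step 1 follows.

\emph{Step 2.} Let $x\in\Phi(\MM)\{\!\{u\}\!\}$, and form the formal power series
\[
g=\sum_jg_ju^j=(1-uU)^{-1}\mathsf fx .
\]
We must show that $g$ is entire. Fix $\nu$. By Proposition \ref{vanish}(1), $\Phi_\nu(\MM)$ is a closed subspace of a finite sum of copies of $\ind\cD_\nu(\MM)$. Write this sum as $\cB\hot S_\nu$, with $\cB$ a Banach $D_\nu(J')$-module. Each $g_j$ is then a $\cB$-valued analytic function of $h$.

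On cochains, $U$ extends to an analytic family $U(h)$ of operators on $\cB$. The element defining $U$ acts compactly on $D_\nu(N^\circ N_Q^\circ)$ and commutes with $J'$. So $U(h)$ is a norm limit of $D_\nu(J')$-linear operators with finitely generated image. Therefore the injective operator $1-uU(h)$ on $\cB\langle p^au\rangle$ has finitely generated cokernel over the noetherian Banach algebra $D_\nu(J')\langle p^au\rangle$. Its image is then closed, so it is bounded below. Such a bound is stable under small perturbations, so it is uniform on the compact set $\mathfrak t^*(\Z_p)$ of weights with coordinates in $\Z_p$.

By Step 1, $g(h)\in\cB\langle p^au\rangle$ for a dense set of $h\in\mathfrak t^*(\Z_p)$. For these $h$, and by continuity for all $h\in\mathfrak t^*(\Z_p)$, we get $\|g_j(h)\|\le C_ap^{-aj}$. Since $a$ is arbitrary,
\[
\|g_j\|_{\Z_p}^{1/j}\to0,
\]
where $\|\cdot\|_{\Z_p}$ is the supremum over $\mathfrak t^*(\Z_p)$.

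\emph{Step 3.} Given $\nu'$, choose $\lambda'\geq1$ such that $\mathrm{Sp}\,S_{\nu'}$ lies in the polydisc of radius $\lambda'$. Choose $\nu$ such that $\mathrm{Sp}\,S_\nu$ contains the polydisc of some radius $\lambda>p\lambda'$. The Gauss norms satisfy $\|g_j\|_\lambda\le C^{j+1}$. By Mahler expansion, a polynomial of degree less than $k$ satisfies $\|\cdot\|_{\lambda'}\le(p\lambda')^k\|\cdot\|_{\Z_p}$. Truncating $g_j$ in degree $k$ gives
\[
\|g_j\|_{\lambda'}\le\max\big((p\lambda')^k\|g_j\|_{\Z_p},\ (p\lambda'/\lambda)^k\|g_j\|_\lambda\big).
\]
Take $k=k_0j$. Then $\limsup_j\|g_j\|_{\lambda'}^{1/j}\le C(p\lambda'/\lambda)^{k_0}$ for every $k_0$. So $g$ is entire with values in $\Phi_{\nu'}(\MM)$, for every $\nu'$.
\end{proof}

Let $\nabla$ be the derivative of the action of $\Gamma$ on the $\tau$-component of $D^+_{\mathrm{dif}}/t^k$ of the universal representation. Over an affinoid of $\fX$ and at a large cyclotomic level, it is an endomorphism of a vector bundle. For a wall $\fw$, let $\mathsf P_{\fw,k}$ be the monic polynomial whose roots are the \emph{distinct} functions on $\fw$ among the $h_{\tau,i}+a$, for $1\le i\le n$ and $0\le a<k$. The equation $\mathsf P_{\fw,k}(\nabla)=0$ does not depend on the cyclotomic level. It defines a closed subspace of $\fX\times\fw$, possibly nonreduced, with ideal $\mathfrak a_{\fw,k}$.

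\begin{proposition}\label{walls}
If the type $C$ of $\fw$ is an interval or has two elements, then $\mathfrak a_{\fw,k}$ kills $\Phi(\LL_\fw)$.
\end{proposition}

\begin{proof}
We prove this for each $\Phi_\nu$. Suppose $C$ is an interval. Then dominant weights are dense in $\fw(\Z_p)$. For a de Rham representation with weights $h$, the operator $\nabla$ is semisimple with eigenvalues $h_{\tau,i}+a$. We conclude by Lemmas \ref{dense} and \ref{ord}.

Suppose $C=\{i,j\}$ with $j>i+1$, and use induction on $j-i$. Let $h\mapsto h'$ exchange the entries $j-1$ and $j$ at $\tau$. It carries $\fw$ to a wall $\fw'$ of type $\{i,j-1\}$. Let $h\in\fw$ be integral with $a=h_{\tau,j}-h_{\tau,j-1}>0$; such points are dense in $\fw(\Z_p)$. Let $\alpha$ be the simple root $(j-1,j)$ at $\tau$. Its coroot is not constant on $\fw'$, so the piece of $\LL_{\fw'}$ of degree $a\alpha$ is free of rank one over $\fw'$. In the fiber at $h'$ it is spanned by a singular vector of weight $h$. So $\sL(h)$ is a subquotient of that fiber, up to a shift of grading, which does not affect the action of $\cO(\fX)$. The specialization of $\mathfrak a_{\fw',k}$ at $h'$ is the specialization of $\mathfrak a_{\fw,k}$ at $h$. By induction and exactness it kills $\Phi_\nu(\sL(h))$, and Lemma \ref{dense}(1) finishes the proof.
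\end{proof}

\subsection{The Shapovalov Map}

By Corollary \ref{transfer}(1) and Proposition \ref{support}, $(r,\delta_v)$ lies on $X_\tri(\ov r)$. At any point of $X_\tri(\ov r)$, the Sen weights are the weights of the character, and $D_\rig[1/t]$ has a triangulation with that character as parameter \cite[Theorem 6.3.13]{KPX}, \cite[Proposition 2.9]{BHS1}. \emph{We now assume that $\delta_v$ is regular and generic.}

From here on, $h$ denotes a reordering of the weight of $\delta_v$ that changes each entry by an integer. Let $\delta(h)=\delta_v\gamma^{-1}$ be the algebraic twist of weight $h$. We shift $\sM(h)$ and $\sL(h)$ by $\gamma$ without changing the notation. Let $S_0$ be the localization of $S$ at the weight of $\delta_v$. The functor $\cF$ factors through $M\mapsto M\otimes_SS_0$. Put $\wt\sM(h)=\MM\langle\gamma\rangle\otimes_SS_0$. It is a Verma module of weight $(h_{\tau,i}+\kappa_{\tau,i})$, where the $\kappa_{\tau,i}$ are coordinates on $S_0$ independent of $h$. Since $\cF$ is exact and $S_0$-linear, it commutes with tensoring by finitely generated $S_0$-modules. So it takes $S_0$-flat objects to $S_0$-flat modules.

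Translation by $\gamma$ makes the completed local ring of $X_\tri(\ov r)$ at $(r,\delta(h))$, with scalars extended to $\ov L$, a quotient $\cA_h$ of $\hO$. We put $\cA_h=0$ if this point is not on $X_\tri(\ov r)$. By Proposition \ref{support}, $\cF(\wt\sM(h))$ is an $\cA_h$-module. The ring $\cA_h$ is $S_0$-torsion free, because $X_\tri(\ov r)$ is reduced and $U^{\mathrm{reg}}_\tri$ is dense and smooth over $\cT^n$ \cite[Th\'eor\`eme 2.6]{BHS1}. Let $\cA$ be the image of $\hO$ in $\prod_h\cA_h$.

\begin{lemma}\label{triang}
Over every Artinian quotient of $\cA$, the module $D_\rig[1/t]$ of the universal representation has a unique triangulation with the universal parameter.
\end{lemma}

\begin{proof}
Compare \cite[\S2.3]{BC} and \cite[\S3.7]{BHS2}. We argue before extending scalars. By genericity and \cite[Proposition 6.2.8]{KPX}, there are no nonzero maps between distinct $\rob(\delta_{v,i})[1/t]$, and each has endomorphism ring $L$. This gives uniqueness.

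The triangulation exists over a proper birational modification of $X_\tri(\ov r)$ \cite[Corollary 6.3.10]{KPX}. By the theorem on formal functions and Chevalley's lemma, $\cA$ has a cofinal system of Artinian quotients $A$, each embedded in a finite $A$-algebra $A'$ over which the triangulation exists. Let $\mathcal M=D_\rig(r_A)(\delta_{A,1}^{-1})[1/t]$. The functor $E\mapsto H^0(\mathcal M\otimes_AE)$ is left exact, and the dimension of its value is at most $\dim_LE$. Equality holds for $A'$, hence for its submodule $A$. So some invariant vector of $\mathcal M$ is nonzero modulo the maximal ideal. It spans a direct summand, which is the first step of the triangulation. Now pass to the quotient and repeat.
\end{proof}

At the closed point, this triangulation meets $D_\rig(r)$ in a triangulation whose parameter has the form $\delta(h^0)$. This defines $h^0$.

Fix $\tau$ and drop it from the notation. For Sen weights $a$, $a'$, write $a'\le a$ if $a-a'\in\Z_{\geq0}$. Extend $\tau$ to an embedding of $K(\mu_{p^\infty})$ in $\ov L$, and base change $D_{\mathrm{dif}}$ along it. For each maximal Sen weight $a$, take the generalized eigenspace of $\nabla$ for $a$, with the operator $\psi=\nabla-a$. This construction is exact, and the eigenspace is a direct summand of $D^+_{\mathrm{dif}}/t^k$ for large $k$. Summing over the maximal weights and passing to the limit over Artinian quotients, we get a free $\cA$-module $\mathbf V$ of rank $n$ with an operator $\psi$. It plays the role of the twisted $D_{\mathrm{pdR}}$ of \cite[\S3]{Qian}, and carries two structures.
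\begin{itemize}
\item The $t$-adic filtration gives a basis $(e_a)$ indexed by the Sen weights, with $\psi e_a\in\sum_{a'\le a}\cA e_{a'}$. Over $\cA_h$ the Sen operator has eigenvalues $h_i+\kappa_i$, so the diagonal entry of $\psi$ at $e_{h_i}$ is $\kappa_i$.
\item Lemma \ref{triang} gives a $\psi$-stable full flag $\Fil_\bullet$, and $\psi$ acts on $\Fil_i/\Fil_{i-1}$ by $\kappa_i$.
\end{itemize}
We say that an identity between matrices holds on a module if the entries of the difference kill that module. Let $\fw$ be a wall through $h$ as in Proposition \ref{walls}, of nonempty type $C$. Let $\kappa_C$ be the common value on $\fw$ of the $\kappa_i$, $i\in C$. Removing the invertible factors from $\mathsf P_{\fw,k}(\nabla)$, we find that
\begin{equation}\label{semisimple}
(\psi-\kappa_C)\prod_{i\notin C}(\psi-\kappa_i)=0\quad\text{holds on }\cF(\LL_\fw\langle\gamma\rangle).
\end{equation}

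For a set $\Omega$ of $k$ Sen weights, let $\Delta_\Omega\in\cA$ be the corresponding Pl\"ucker coordinate of $\Fil_k$. Put $\Omega_k(h)=\{h_1,\dots,h_k\}$. Write $\Omega'\le\Omega$ if there is a bijection $a'\mapsto a$ between them with $a'\le a$.

\begin{lemma}\label{plucker}
\begin{enumerate}
\item In $\cA_h$ we have $\Delta_\Omega=0$ unless $\Omega\le\Omega_k(h)$. The element $\Delta_{\Omega_k(h)}$ becomes a unit there once the differences $\kappa_i-\kappa_j$ are inverted.
\item $\Delta_{\Omega_k(h^0)}$ is a unit, and $\Delta_\Omega\in\fm$ unless $\Omega\le\Omega_k(h^0)$.
\item If $\cA_h\ne0$, then $h^0\preceq h$. If moreover $h\neq h^0$, then $\Delta_{\Omega_k(h)}\in\fm$ for some $\tau$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\cA_h$ with the differences inverted, $\mathbf V$ is a sum of eigenlines. The line for $\kappa_i$ is spanned by $e_{h_i}$ plus lower terms, and $\Fil_k$ is the sum of the first $k$ lines. As $\cA_h$ is $S_0$-torsion free, (1) follows. Modulo $\fm$, $\Fil_k$ comes from a direct summand of the $\rob$-module $D_\rig(r)$ with Sen weights $\Omega_k(h^0)$. So it has a basis of vectors $e_a$ plus lower terms, for $a\in\Omega_k(h^0)$. This gives (2). If $\cA_h\ne0$, then (1) and (2) give $\Omega_k(h^0)\le\Omega_k(h)$ for all $\tau$ and $k$. This is the tableau criterion for $h^0\preceq h$. If $h\ne h^0$, one of these inequalities is strict, and (2) applies.
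\end{proof}

Let $\wt\sM^\vee(h)$ be the dual Verma module over $S_0$. It contains $\wt\sM(h)$, through the Shapovalov form. Let $\fp$ be a prime of $S_0$ of height one. By Shapovalov's determinant formula \cite[\S5.8]{Hum}, the two modules agree at $\fp$ unless, for some embedding,
\begin{equation}\label{sub}
\fp=(\kappa_i-\kappa_j),\qquad i<j,\qquad h_i-h_j\in\Z_{>0}.
\end{equation}
In case \eqref{sub}, let $h'$ be $h$ with $h_i$ and $h_j$ exchanged. The formula says that $(\wt\sM^\vee(h)/\wt\sM(h))_\fp$ has the same character as $(\wt\sM(h')/\fp)_\fp$. The latter is a simple Verma module, so the two are isomorphic. In particular, a nonzero element of $S_0$ multiplies $\wt\sM^\vee(h)$ into $\wt\sM(h)$, so $\cF(\wt\sM^\vee(h))$ is defined.

Fix $\tau$ and $k$. Consider the lower parabolic subalgebra with blocks $(k,n-k)$ at $\tau$ and a single block at the other embeddings. Let $\wt\sM'(h)$ be induced from the dual Verma module of its Levi factor. It is $S_0$-flat, and $\wt\sM(h)\subset\wt\sM'(h)\subset\wt\sM^\vee(h)$.

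\begin{proposition}\label{shap}
The element $\Delta=\Delta_{\Omega_k(h)}$ is injective on $\cF(\wt\sM^\vee(h))$, and
\[
\cF(\wt\sM'(h))=\Delta\cdot\cF(\wt\sM^\vee(h)).
\]
\end{proposition}

\begin{proof}
Write $\cF'\subset\cF^\vee$ for the two modules. They are $\cA_h$-modules, flat over $S_0$. By Lemma \ref{plucker}(1), $\Delta$ is injective on $\cF^\vee$, so $\Delta\cF^\vee$ is flat too. A flat module over a normal noetherian domain is the intersection of its localizations at the primes of height one. So we may localize at such a prime $\fp$.

If $\fp$ contains no difference $\kappa_i-\kappa_j$ at $\tau$, then $\Delta$ is a unit. Otherwise let $\fp=(\kappa)$, with $\kappa=\kappa_i-\kappa_j$ and $i<j$. Over $(\cA_h)_\fp$, the module $\mathbf V$ is the sum of the eigenlines for the $\kappa_l$ with $l\ne i,j$, and of a $\psi$-stable plane $\mathbf E$. A unitriangular change of the basis $(e_a)$ does not change $\Delta$, by Lemma \ref{plucker}(1). So we may assume that the lines are spanned by the $e_{h_l}$, and $\mathbf E$ by $e_{h_i}$ and $e_{h_j}$. The flag is compatible with this decomposition. Hence $\Delta$ is a unit unless $i\le k<j$. In that case $\Fil_k\cap\mathbf E$ is spanned by a unimodular vector $\Delta e_{h_i}+\Delta'e_{h_j}$, and $\Delta'=0$ unless $h_j\le h_i$.

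Thus $\Delta$ is a unit except when \eqref{sub} holds at $\tau$ with $i\le k<j$. Outside this case $\wt\sM'(h)_\fp=\wt\sM^\vee(h)_\fp$. Indeed, either \eqref{sub} fails, or it holds for a root of the Levi factor, and then $(\wt\sM'(h)/\wt\sM(h))_\fp$ is a nonzero submodule of a simple module.

In the remaining case $\wt\sM'(h)_\fp=\wt\sM(h)_\fp$. On $\mathbf E$ we have $\psi e_{h_j}=\kappa_je_{h_j}$ and $\psi e_{h_i}=\kappa_ie_{h_i}+\beta e_{h_j}$ for some $\beta$. Since $\psi$ acts on $\Fil_k\cap\mathbf E$ by $\kappa_i$, we get $\beta\Delta=\kappa\Delta'$. By unimodularity there is an element $\xi$ of the ideal $(\kappa,\beta)$ with
\[
\kappa=\xi\Delta,\qquad\beta=\xi\Delta'.
\]
Now $\cF^\vee_\fp/\cF'_\fp$ is a quotient of $\cF(\wt\sM(h'))_\fp$, and $\Delta=0$ in $\cA_{h'}$ by Lemma \ref{plucker}(1). So $\Delta\cF^\vee_\fp\subset\cF'_\fp$. On the other hand, $\wt\sM(h)_\fp/\kappa\wt\sM^\vee(h)_\fp$ is the localization of $\LL_\fw\langle\gamma\rangle$, where $\fw$ is the wall of type $\{i,j\}$ through $h$. By \eqref{semisimple}, both $\kappa$ and $\beta$ kill $\cF'_\fp/\kappa\cF^\vee_\fp$. So $\xi\cF'_\fp\subset\kappa\cF^\vee_\fp=\xi\Delta\cF_\fp^\vee$. The element $\xi$ divides $\kappa$, so it is injective. We get $\cF'_\fp\subset\Delta\cF^\vee_\fp$.
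\end{proof}

We need a parabolic variant for the map in the opposite direction. Assume that the weights are integers. Fix $\tau$ and $j<j'$, and let $a_0>\dots>a_k$ be the numbers $h^0_j,\dots,h^0_{j'}$. Put $\kappa=\kappa_j$. Let $\wt\sN_i$ be the parabolic Verma module of $\mathfrak{gl}_{k+1}$ over $L[\kappa]_{(\kappa)}$, for the Levi factor $\mathfrak{gl}_1\times\mathfrak{gl}_k$, whose weight is $a_i+\kappa$ followed by the other $a_l$ in decreasing order. Let $\sN_i$ be its special fiber and $\sL_i$ the simple quotient, and put $\sL_{k+1}=0$. By Jantzen's determinant formula \cite{Jan}, $\wt\sN_i^\vee/\wt\sN_i$ has the character of the alternating sum $\sN_{i+1}-\sN_{i+2}+\cdots$. Descending induction on $i$ gives
\[
\wt\sN_i^\vee/\wt\sN_i\cong\sL_{i+1},\qquad\wt\sN_i/\kappa\wt\sN_i^\vee\cong\sL_i,\qquad0\to\sL_{i+1}\to\sN_i\to\sL_i\to0 .
\]
Multiplication by $\kappa$ induces a map $\iota_i:\sN_i^\vee\to\sN_i$ with kernel $\sL_i$.

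Place $\mathfrak{gl}_{k+1}$ in the positions $j,\dots,j'$ at $\tau$, and give the other positions their weights from $h^0$. Let $\Ind$ denote parabolic induction to $\mathfrak{gl}_n$, followed by tensor product with a fixed quotient of a Verma module of our block at the other embeddings. Then $\Ind\wt\sN_i$ is a quotient of some $\wt\sM(h^{(i)})$, and we grade it accordingly.

\begin{proposition}\label{parab}
Suppose that $\psi$ vanishes modulo $\fm$ on $\Fil_{j'}/\Fil_{j-1}$. Then $\cF(\Ind\iota_i)$ is the product of an element of $\fm$ and an equivariant isomorphism.
\end{proposition}

\begin{proof}
Put $\cG=\cF\circ\Ind$. We work over the image of $\cA$ in $\prod_i\cA_{h^{(i)}}$. For $l=j-1$ and $l=j'$ we have $\Omega_l(h^{(i)})=\Omega_l(h^0)$. By Lemma \ref{plucker}, after a unitriangular change of basis, both $\Fil_{j-1}$ and $\Fil_{j'}$ are spanned by basis vectors. So $\mathbf V'=\Fil_{j'}/\Fil_{j-1}$ has the basis $e_{a_0},\dots,e_{a_k}$, in which $\psi$ is triangular. Let $\omega=\sum\omega_le_{a_l}$ span $\Fil_j/\Fil_{j-1}$. Choose a linear form $\omega^*$ on $\mathbf V'$ with $\omega^*(\omega)=1$, and put $\xi_l=\omega^*(\psi e_{a_l})$. By hypothesis $\xi_l\in\fm$.

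Let $\fw$ be a wall whose type $C$ is an interval. On the subquotient of the flag given by $C$, each $\psi-\kappa_l$ with $l\notin C$ has determinant a power of $\kappa_C-\kappa_l$. This element is injective on $\cF(\LL_\fw\langle\gamma\rangle)$. So by \eqref{semisimple}, the identity $\psi=\kappa_C$ for that subquotient holds on $\cF(\LL_\fw\langle\gamma\rangle)$.

Take $C=\{j+1,\dots,j'\}$. Then $\Ind\wt\sN_i$ is a quotient of such an $\LL_\fw\langle\gamma\rangle$, killed by $\kappa_C$. So $\psi e_{a_l}=\xi_l\omega$ holds on $\cG(\wt\sN_i)$ for all $l$. Comparing the coefficients of $e_{a_i}$ for $l=i$ and $l=i+1$, we get
\[
\xi_i\omega_i=\kappa\quad\text{and}\quad\xi_{i+1}\omega_i=0\qquad\text{on }\cG(\wt\sN_i).
\]
Since $\kappa$ is injective on $\cG(\wt\sN_i)$, so are $\xi_i$ and $\omega_i$, and $\xi_{i+1}$ kills it. In particular $\xi_{i+1}$ kills its subquotient $\cG(\sL_{i+1})$. Taking $C=\{j,\dots,j'\}$ shows that $\xi_0$ kills $\cG(\sL_0)$. So for every $i$,
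\[
\xi_i\,\cG(\wt\sN_i)\subset\kappa\,\cG(\wt\sN_i^\vee).
\]
By Lemma \ref{plucker}(1), $\omega_i=0$ in $\cA_{h^{(i+1)}}$, so $\omega_i$ kills $\cG(\sL_{i+1})$. Hence $\omega_i\cG(\wt\sN_i^\vee)\subset\cG(\wt\sN_i)$, and multiplying by $\xi_i$ gives the opposite inclusion. Thus $\xi_i^{-1}\kappa$ is an isomorphism from $\cG(\wt\sN_i^\vee)$ to $\cG(\wt\sN_i)$. It is equivariant, because $\xi_i$ is injective and commutes with all the operators. Reducing modulo $\kappa$ proves the claim.
\end{proof}

\section{The proof}\label{s4}

We keep the notation of Section \ref{s3}, with $\delta$ regular and generic. Suppose that $M^v$ is such that $\sH^*(\sL(h))\neq0$ for some $h$, and let $q_0$ be the least degree in which this happens for any $h$. Then $\sH^{q_0}$ is left exact on finite length modules whose constituents are among the $\sL(h)$.

\begin{proposition}\label{comp}
We have $\sH^{q_0}(\sM(h))\ne0$ for every $h\succeq h^0$.
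\end{proposition}

\begin{proof}
By Corollary \ref{transfer}(1) and Lemma \ref{plucker}(3), $\sH^*(\sL(h))\neq0$ implies $\cA_h\ne0$ and $h\succeq h^0$. Choose $h$ minimal with $\sH^{q_0}(\sL(h))\ne0$, and suppose $h\neq h^0$. Choose $\tau$ and $k$ with $\Delta_{\Omega_k(h)}\in\fm$. Let $\iota:\sM'(h)\to\sM^\vee(h)$ be the special fiber of the inclusion in Proposition \ref{shap}. By that proposition, $\cF(\iota)$ is the product of $\Delta_{\Omega_k(h)}$ and an equivariant isomorphism.

Since $\sL(h)\subset\sM^\vee(h)$, we have $\sH^{q_0}(\sM^\vee(h))\neq0$. Corollary \ref{transfer}(2) then gives $\sH^{q_0}(\ker\iota)\ne0$. But $\iota$ is an isomorphism in the highest weight, so the constituents of its kernel are of the form $\sL(h')$ with $h'\prec h$. This contradicts minimality.

So $\sH^{q_0}(\sL(h^0))\ne0$. The other constituents of $\sM(h^0)$ have no cohomology, so $\sH^{q_0}(\sM(h^0))\ne0$. Finally $\sM(h^0)\subset\sM(h)$ for $h\succeq h^0$, and $\sH^{q_0}$ is left exact.
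\end{proof}

\begin{proposition}\label{class}
Assume that the weights are integers. Let $j_0\le j'$, and suppose that for every $\tau$ the operator $\psi$ vanishes modulo $\fm$ on $\Fil_{j'}/\Fil_{j_0-1}$. Let $h$ be obtained from $h^0$ by putting the entries $j_0,\dots,j'$ in decreasing order. Let $M$ be the parabolic Verma module of weight $h$ for the Levi subgroup with the single nontrivial block $\{j_0,\dots,j'\}$. Then $\sH^{q_0}(M)\neq0$.
\end{proposition}

\begin{proof}
Start from $\sM(h^0)$. We treat one $\tau$ at a time, and let $j$ decrease from $j'-1$ to $j_0$. At each stage, the module already known to have nonzero $\sH^{q_0}$ is $\Ind\sN_i$, where $a_i=h^0_j$. By Proposition \ref{parab} and Corollary \ref{transfer}(2), $\sH^{q_0}(\Ind\iota_i)$ is not injective. So $\sH^{q_0}(\Ind\sL_i)\ne0$. If $i>0$, then $\sL_i\subset\sN_{i-1}$ gives $\sH^{q_0}(\Ind\sN_{i-1})\ne0$, and we repeat. We end with $\Ind\sL_0$, which is the starting module of the next stage. The last module obtained is $M$.
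\end{proof}

\begin{lemma}\label{swap}
Assume that the weights are integers and that no $\epsilon\delta_{v,i}\delta_{v,j}^{-1}$ is algebraic. Then every triangulation of $D_\rig(r)[1/t]$ has a parameter $\delta''_v$ such that replacing $\delta_v$ by $\delta''_v$ in $\delta$ gives an element of $\cE(\rho)$.
\end{lemma}

\begin{proof}
The graded pieces of the given triangulation $\mathcal M_\bullet$ are simple and pairwise nonisomorphic. If the first step $\mathcal M'_1$ of another triangulation is isomorphic to the $j$-th piece, then $\mathcal M_j=\mathcal M_{j-1}\oplus\mathcal M'_1$. So it can be moved to the front by exchanging adjacent steps. By induction, any two triangulations are related by such exchanges. It suffices to treat one exchange, of the steps $i$ and $i+1$.

Then $\mathcal M_{i+1}/\mathcal M_{i-1}$ is split, so $\psi$ vanishes modulo $\fm$ on $\Fil_{i+1}/\Fil_{i-1}$. Take for $M^v$ the Verma module of $\delta$. Proposition \ref{class} gives $\sH^{q_0}(M)\ne0$, where $M$ is induced from an algebraic representation $V$ of a Levi subgroup $H\cong GL_2(K)\times(K^\times)^{n-2}$. For large $\nu$, the finite slope cohomology can be computed with $D(I)\otimes_{D(H(\nu)\ov N^\circ)}V$ in place of $\cD(M)$.

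In the cohomology with these coefficients, take the generalized eigenspace for $\rho$, for $\chi$ at the other places, and for $\chi$ on the center of $H$. It is finite dimensional. The positive part of the Hecke algebra of $H$ of level $H(\nu)(H\cap\ov N^\circ)$ acts on it, with central elements acting invertibly, so the whole Hecke algebra acts. Write $\delta_{v,l}$ as the product of an algebraic character and a smooth character $\phi_l$. Some simple subquotient comes from an irreducible smooth representation of $H$ whose Jacquet module contains the character attached to $(\phi_l)_l$. By hypothesis $\phi_i/\phi_{i+1}\neq|\cdot|_K^{\pm1}$. So this representation is a full principal series, and its Jacquet module also contains the character with $\phi_i$ and $\phi_{i+1}$ exchanged.

The exchanged Hecke character therefore occurs with $\rho$ in the cohomology of $\cD(M\boxtimes M^v)$. Since $M$ has a finite resolution by sums of Verma modules, it occurs for one of them.
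\end{proof}

We can now prove the main theorem, which contains Theorems \ref{thmA} and \ref{thmB}.

\begin{theorem}\label{main}
Assume (H1) and (H2), and let $\delta\in\cE(\rho)$ be regular and generic. Let $\delta'$ be a character of $\prod_{v|p}(F_v^\times)^n$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\delta'\delta^{-1}$ is algebraic;
\item[(b)] the weights of $\delta$ are integers, and no $\epsilon\delta_{v,i}\delta_{v,j}^{-1}$ is algebraic.
\end{itemize}
Then the following conditions are equivalent:
\begin{enumerate}
\item $\delta'\in\cE(\rho)$.
\item $(\rho_v,\delta'_v)\in X_\tri(\ov\rho_v)$ for every $v|p$.
\item For every $v|p$, $D_\rig(\rho_v)$ has a triangulation with parameter $\preceq\delta'_v$.
\end{enumerate}
Moreover, if every $\rho_v$ is de Rham, then $\rho$ is attached to a regular algebraic cuspidal automorphic representation of $GL_n(\mathbb A_F)$.
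\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$: Apply Corollary \ref{transfer}(1) and Proposition \ref{support} with $\delta'$ in place of $\delta$. This uses neither regularity nor genericity.

$(2)\Rightarrow(3)$: The weights of $\delta'_v$ are the Sen weights of $\rho_v$, and $D_\rig(\rho_v)[1/t]$ has a triangulation with parameter $\delta'_v$. By the Jordan--H\"older theorem, $\delta'_v$ is a permutation of $\delta_v$ up to algebraic characters. So it is regular and generic. Lemmas \ref{triang} and \ref{plucker} are purely local, so they apply at $(\rho_v,\delta'_v)$. Lemma \ref{plucker}(3) gives the claim.

$(3)\Rightarrow(1)$: In case (b), we apply Lemma \ref{swap} at each place in turn, and so reduce to case (a). In case (a), the triangulation in (3) has parameter $\delta(h^0)$, by the uniqueness in Lemma \ref{triang}. So $\delta'_v=\delta(h_v)$ with $h_v\succeq h^0$. The Verma module of $\delta$ has nonzero $\sH^*$. By Proposition \ref{comp}, this remains true when its factor at $v$ is replaced by $\sM(h_v)$. Doing so at each place gives $\delta'\in\cE(\rho)$.

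Finally, suppose that every $\rho_v$ is de Rham. Then the weights are integers and $\psi$ vanishes modulo $\fm$. Apply Proposition \ref{class} with $j_0=1$ and $j'=n$ at each place in turn. We obtain an irreducible algebraic representation $V$ of $\mathrm{Res}_{F/\Q}GL_n$ such that $\rho$ occurs in $H^*(X,\cD_\nu(V))$ for large $\nu$. By (D2) and Shapiro's lemma, this is the cohomology of $V$ at a finite level. Since $\ov\rho$ is absolutely irreducible, Franke's theorem shows that the eigensystem belongs to a regular algebraic cuspidal automorphic representation \cite[Theorem 2.4.10]{ACC}.
\end{proof}

\begin{thebibliography}{AHTW}

\bibitem[AC]{AC} L. A'Campo, \emph{Rigidity of automorphic Galois representations over CM fields}, Int. Math. Res. Not. (2024), 4541--4623.

\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne and D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

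\bibitem[ACC+]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor and J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem[BC]{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[Ber]{Berg} J. Bergdall, \emph{Ordinary modular forms and companion points on the eigencurve}, J. Number Theory 134 (2014).

\bibitem[BeCo]{BeCo} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).

\bibitem[Bre]{Bre} C. Breuil, \emph{Vers le socle localement analytique pour $GL_n$ II}, Math. Ann. 361 (2015).

\bibitem[BE]{BE} C. Breuil and M. Emerton, \emph{Repr\'esentations $p$-adiques ordinaires de $GL_2(\Q_p)$ et compatibilit\'e local-global}, Ast\'erisque 331 (2010).

\bibitem[BHS1]{BHS1} C. Breuil, E. Hellmann and B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).

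\bibitem[BHS2]{BHS2} C. Breuil, E. Hellmann and B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).

\bibitem[CN]{CN} A. Caraiani and J. Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

\bibitem[CS]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

\bibitem[Che]{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, Automorphic forms and Galois representations, Vol. 1, Cambridge Univ. Press, 2014.

\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Din]{Ding} Y. Ding, \emph{Companion points and locally analytic socle for $GL_2(L)$}, arXiv:1602.08859.

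\bibitem[EGH]{EGH} M. Emerton, T. Gee and E. Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.

\bibitem[Fu]{Fu} W. Fu, \emph{A derived construction of eigenvarieties}, arXiv:2110.04797.

\bibitem[Han]{Han} D. Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, with an appendix by J. Newton, J. Reine Angew. Math. 730 (2017).

\bibitem[HHS]{HHS} E. Hellmann, V. Hernandez and B. Schraen, \emph{Patching and multiplicities of $p$-adic eigenforms}, arXiv:2406.01129.

\bibitem[Hum]{Hum} J. Humphreys, \emph{Representations of semisimple Lie algebras in the BGG category $\cO$}, Amer. Math. Soc., 2008.

\bibitem[Jan]{Jan} J. C. Jantzen, \emph{Kontravariante Formen auf induzierten Darstellungen halbeinfacher Lie-Algebren}, Math. Ann. 226 (1977).

\bibitem[JN]{JN} C. Johansson and J. Newton, \emph{Extended eigenvarieties for overconvergent cohomology}, Algebra Number Theory 13 (2019).

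\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Kis]{Kis} M. Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).

\bibitem[Kos]{Kos} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.

\bibitem[McD]{McD} V. McDonald, \emph{Eigenvarieties over CM fields and trianguline representations}, arXiv:2504.18319.

\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[Qia]{Qian} L. Qian, \emph{The local companion points conjecture}, arXiv:2510.00281.

\bibitem[Schm]{Schm} T. Schmidt, \emph{Auslander regularity of $p$-adic distribution algebras}, Represent. Theory 12 (2008).

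\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem[Scho]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Wal]{Wal} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, Operator algebras and group representations II, Pitman, 1984.

\bibitem[Wu]{Wu} Z. Wu, \emph{Companion points on the eigenvariety with non-regular weights}, arXiv:2108.13879.

\end{thebibliography}

\end{document}
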